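\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Soliton resolution for the Skyrme model]{Soliton resolution and a global Morawetz estimate for the equivariant Skyrme model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behavior of all finite energy, spherically symmetric solutions of the Skyrme model in $3+1$ dimensions. The Cauchy problem is globally well posed in the energy space, and every solution converges in the energy norm to the sum of a free wave and the unique static solution of the same degree. The proof starts from estimates for incoming and outgoing waves outside the core of the soliton and carries the resulting information inward. It also gives a global Morawetz estimate for the distance to the soliton, with a constant depending only on the degree and the energy. No smallness or additional regularity is assumed.
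\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{eq:sk}
(r^2+2\sin^2u)(u_{tt}-u_{rr})-2ru_r+\sin(2u)\Big(1+u_t^2-u_r^2+\frac{\sin^2u}{r^2}\Big)=0
\end{equation}
for a real function $u(t,r)$, $r>0$. It is the spherically symmetric (hedgehog) reduction of Skyrme's model of the nucleon \cite{Sk}. Wave maps from $\R^{1+3}$ to the three-sphere have no finite energy solitons and can blow up \cite{Sh}. Skyrme added a quartic term to their Lagrangian, which changes the conserved energy to
\[
E(u)=\int_0^\infty e(u)\,dr,\qquad e(u)=\frac12(r^2+2\sin^2u)(u_t^2+u_r^2)+\sin^2u+\frac{\sin^4u}{2r^2}.
\]
A function of finite energy has limits in $\pi\mathbb Z$ at $r=0$ and $r=\infty$. We normalize $u(\infty)=0$ and write $u(0)=N\pi$. The integer $N$ is the degree, or baryon number, and $\cE_N$ denotes the set of finite energy pairs $\vec u=(u,u_t)$ of degree $N$. Linearizing at $u=0$ gives the free equation and its conserved norm:
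\begin{equation}\label{eq:free}
v_{tt}-v_{rr}-\frac2rv_r+\frac2{r^2}v=0,\qquad \|\vec v\|_{\cE}^2=\int_0^\infty r^2(v_t^2+v_r^2)+2v^2\,dr .
\end{equation}

Each degree contains a static solution, the Skyrmion. The soliton resolution conjecture for \eqref{eq:sk} predicts that every solution radiates its excess energy and settles down to the Skyrmion of its degree. The numerical study of Bizo\'n, Chmaj and Rostworowski \cite{BCR} supports this picture in degree one. We know of no earlier proof, even for small perturbations of the degree one Skyrmion. We prove the conjecture for every degree and all finite energy data.

The usual route to large data asymptotics is a Morawetz estimate, and the soliton obstructs it. Soffer and Stewart \cite{SS} faced the same obstruction for the defocusing Schr\"odinger equation with a trapping potential. They gave up on the trapping region and proved Morawetz estimates in its exterior, where the spatial decay of the interaction becomes integrability in time. They then controlled incoming waves from the past and outgoing waves from the future. We use a version of this last step, with the core of the Skyrmion in place of the potential.

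\subsection{Related work}

\subsubsection{The Skyrme model}
Static solutions were constructed by Kapitanski and Ladyzhenskaya \cite{KL} and by McLeod and Troy \cite{MT}, who also studied their monotonicity and uniqueness. Creek, Donninger, Schlag and Snelson \cite{CDSS} proved linear stability in degree one. Geba, Nakanishi and Rajeev \cite{GNR} proved scattering for small data of degree zero, and Alejo and Maul\'en \cite{AM} proved decay of small solutions by virial estimates. Li \cite{Li} established global existence for large smooth data, and Geba and Grillakis \cite{GG} lowered the regularity required. These two works do not describe the solution as $t\to\infty$. Our change of unknown is due to Li. For the related Adkins--Nappi model, Lawrie and Rodriguez \cite{LR} proved soliton resolution under an a priori bound on a critical norm.

\subsubsection{Exterior propagation estimates}
The method of \cite{SS} builds on the exterior estimates of Liu and Soffer \cite{LS} and on the incoming/outgoing decompositions of Enss \cite{En} and Tao \cite{Tao}. For Schr\"odinger equations it isolates a free wave and leaves a weakly localized remainder, which is not identified. For \eqref{eq:sk} the remainder can be identified.

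\subsubsection{Nonradiative waves}
The principle that a radial wave which does not radiate is static underlies the channel of energy method of Duyckaerts, Kenig and Merle \cite{DKM}. It has been applied to exterior wave maps \cite{KLS} and to the defocusing wave equation with a potential \cite{JLX}. The far-field expansion in Section~\ref{sec:nonrad} is in the spirit of \cite{KLS}. Using the space variable as an evolution variable is an idea from Komech's work on global attraction; see \cite{KK}.

\subsection{Main results}

The notion of solution is given in Section~\ref{sec:semi}. It includes the smooth solutions of \cite{Li}.

\begin{thm}\label{thm:gwp}
For each $N\in\mathbb Z$ and each initial datum in $\cE_N$, equation \eqref{eq:sk} has a unique global solution. Its energy is conserved.
\end{thm}

\begin{thm}\label{thm:main}
For each $N\in\mathbb Z$ there is exactly one static solution $Q_N$ of finite energy and degree $N$, and $Q_0=0$. If $u$ is any solution of degree $N$, there is a solution $u_L$ of \eqref{eq:free} with $\|\vec u_L\|_\cE<\infty$ such that
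\begin{equation}\label{eq:res}
\lim_{t\to\infty}\|\vec u(t)-(Q_N,0)-\vec u_L(t)\|_\cE=0 .
\end{equation}
Moreover $e(u(t))\to e(Q_N)$ in $L^1(0,R)$ for every $R<\infty$, and
\begin{equation}\label{eq:en}
E(u)=E(Q_N)+\tfrac12\|\vec u_L\|_\cE^2 .
\end{equation}
\end{thm}

In particular, all solutions of degree zero scatter, and $Q_N$ minimizes the energy in $\cE_N$. The last theorem shows that the relaxation is uniform on bounded sets of the energy space, in an integrated sense.

\begin{thm}\label{thm:mor}
Every solution of degree $N$ with $E(u)\le E_0$ satisfies
\[
\esssup_{r>0}\int_\R |u(t,r)-Q_N(r)|^2+(r^2+2\sin^2u)\,u_t(t,r)^2\,dt\le C(N,E_0).
\]
\end{thm}

\begin{rmk}
The constant $C(N,E_0)$ comes from a compactness argument and is not explicit. The results concern the spherically symmetric model without a pion mass, and the proof uses both restrictions.
\end{rmk}

\subsection{Difficulties and a sketch of the proof}

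Equation \eqref{eq:sk} is quasilinear and singular at $r=0$. Li's substitution turns it into
\[
\varphi_{tt}-\varphi_{rr}+2r^{-2}\varphi=\cF(r,\varphi).
\]
The energy bound alone gives $|\partial_\varphi\cF|\lesssim\min(r^{-3/2},r^{-3})$. So the interaction is weak compared with $r^{-2}$ on both sides of a bounded shell, which we call the core.

Near the origin, the free Morawetz estimate controls the interaction. This gives Theorem~\ref{thm:gwp} and prevents concentration of energy. Far out, the solution splits into an incoming and an outgoing part, and each can be integrated along light rays. This plays a role similar to that of the commutator calculations of \cite{SS}. It produces the free channel and shows that the flux of free waves is square integrable in time.

At most times, therefore, the solution is close to one that neither emits nor receives radiation. We show that such a solution is static for large $r$, and then for all $r$. A convexity argument shows that the static solution is unique and nondegenerate. Inserting this into the exterior formulas proves Theorem~\ref{thm:main}. Counting the exceptional times proves Theorem~\ref{thm:mor}.

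\section{Preliminaries}

\subsection{Definitions}
We write
\[
S=\sin^2u,\qquad w=r^2+2S,\qquad U=S+\frac{S^2}{2r^2},\qquad \Box=\partial_t^2-\partial_r^2+\frac2{r^2}.
\]
Implicit constants may depend on $N$ and on an upper bound for the energy. Let $\cH$ be the completion of $C_c^\infty(0,\infty)^2$ in the norm
\[
\|\vec\psi\|_\cH^2=\int_0^\infty\psi_r^2+2r^{-2}\psi^2+\psi_t^2\,dr .
\]
By Hardy's inequality, $\vec\psi\in\cH$ exactly when $\psi_r,\psi_t\in L^2$ and $\psi(0)=0$. In that case
\begin{equation}\label{eq:pt}
|\psi(r)|\le r^{1/2}\|\psi_r\|_{L^2}.
\end{equation}
The equation $\Box\psi=0$ says that $\psi/r^2$ is a radial free wave on $\R^{1+5}$, and also that $\psi/r$ solves \eqref{eq:free}. Its flow is unitary on $\cH$, and $\|\vec\psi/r\|_\cE=\|\vec\psi\|_\cH$.

We use two cases of Levinson's theorem \cite[Ch.~3, Thm.~8.1]{CL}.
\begin{itemize}
\item If $rq(r)$ is integrable near $0$ (or near $\infty$), then $\psi''=(2r^{-2}+q)\psi$ has a basis of solutions which, together with their derivatives, are asymptotic there to $r^2$ and $r^{-1}$.
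\item If $q$ is integrable near $\infty$ and $\tau\in\R\setminus\{0\}$, then $\psi''=(q-\tau^2)\psi$ has a basis asymptotic to $e^{\pm i\tau r}$.
\end{itemize}

\subsection{A semilinear equation}\label{sec:semi}
Following \cite{Li}, set
\[
\Lambda(r,u)=\int_0^u\sqrt{r^2+2\sin^2y}\,dy,\qquad \Phi=\Lambda(r,u).
\]
For each $r>0$ the map $u\mapsto\Phi$ is a diffeomorphism of $\R$, with derivative $\sqrt w\ge r$. By the chain rule, the left side of \eqref{eq:sk} equals $\sqrt w\,(\Phi_{tt}-\Phi_{rr}+F)$, where
\[
F=\frac{\sin(2u)\,(r^2+S)}{r^2\sqrt w}+\int_0^u\frac{2\sin^2y}{(r^2+2\sin^2y)^{3/2}}\,dy .
\]
Regard $F$ as a function of $(r,\Phi)$. Using $\partial_\Phi=w^{-1/2}\partial_u$, we find
\[
r^2w^2\partial_\Phi F=(2-4S)(r^2+S)w+4S^2(1-S)+2r^2S=2w^2-4S(r^4+3r^2S+3S^2).
\]
Hence
\begin{equation}\label{eq:W}
\partial_\Phi F=\frac2{r^2}-W,\qquad W=\frac{4S(r^4+3r^2S+3S^2)}{r^2w^2},\qquad 0\le W\le\frac{4S}{r^2}.
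\end{equation}
At $u=Q_1$, this is the potential of the linearized operator in \cite{CDSS}.

Fix a smooth $\zeta$ with $\zeta=1$ for $r\le1$ and $\zeta=0$ for $r\ge2$, and put
\[
\varphi=\Lambda(r,u)-\zeta(r)\Lambda(r,N\pi).
\]
The constants $u=N\pi$ and $u=0$ solve \eqref{eq:sk}. Therefore \eqref{eq:sk} becomes
\begin{equation}\label{eq:phi}
\Box\varphi=\cF(r,\varphi),\qquad \partial_\varphi\cF=W,
\end{equation}
where $\cF$ is smooth for $r>0$ and $\cF(r,0)$ is supported in $[1,2]$.

For $r\le1$, periodicity gives $\varphi=\Lambda(r,u-N\pi)$, and so
\begin{equation}\label{eq:near}
r|u-N\pi|\le|\varphi|,\qquad S\le2\int_0^{|u-N\pi|}|\sin y|\,dy\le\sqrt2\,|\varphi| .
\end{equation}
For $r\ge2$ we have $r|u|\le|\varphi|$. Consequently
\begin{equation}\label{eq:Wb}
W\le 4r^{-2}\ \ (r>0),\qquad W\le6r^{-2}|\varphi|\ \ (r\le1),\qquad W\le4r^{-4}\varphi^2\ \ (r\ge2).
\end{equation}
By \eqref{eq:pt}, on bounded subsets of $\cH$ we have
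\begin{equation}\label{eq:Wc}
W\lesssim\min(r^{-3/2},r^{-3}),\qquad |\cF(r,\varphi)|\lesssim r^{-5/2}\quad(r\ge2).
\end{equation}

\begin{lemma}\label{lem:space}
The map $\vec u\mapsto\vec\varphi$ is a bijection from $\cE_N$ to $\cH$, and $\|\vec\varphi\|_\cH\le C_N(1+E^{1/2})$. For $0<R\le\infty$, the functions
\[
u,\quad\sin u,\quad S/r,\quad\sqrt w\,u_r,\quad\sqrt w\,u_t,\quad ru_r,\quad ru_t
\]
depend continuously in $L^2(0,R)$ on $(\varphi_r,\varphi_t)\in L^2(0,R)^2$. Finally, with $\mathcal V(r,\varphi)=\int_0^\varphi\cF(r,s)\,ds$ and a constant $c_N$,
\begin{equation}\label{eq:Ephi}
E(u)=\tfrac12\|\vec\varphi\|_\cH^2-\int_0^\infty\mathcal V(r,\varphi)\,dr+c_N .
\end{equation}
\end{lemma}

\begin{proof}
We have $\varphi_t=\sqrt w\,u_t$ and $\varphi_r=\sqrt w\,u_r+b(r,u)$. Since $|\Lambda_r(r,u)|\le|u|$, we have $|b|\le|u|+C_N1_{r\le2}$. If $\vec u\in\cE_N$, then $\varphi(0)=0$, and $\|u\|_{L^2}\le2\|ru_r\|_{L^2}$ by Hardy's inequality. This proves the bound on $\vec\varphi$.

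Conversely, let $\vec\varphi\in\cH$. Then $u(0)=N\pi$ by \eqref{eq:near}, and $u(\infty)=0$ by \eqref{eq:pt}. Each of $u$, $\sin u$, $S/r$ and $b$ is a continuous function of $(r,\varphi(r))$ bounded by $C_N(|\varphi|/r+1_{r\le2})$. So the energy is finite, and dominated convergence gives the stated continuity.

By \eqref{eq:Wb}, $|\mathcal V|\le|\cF(r,0)\varphi|+2\varphi^2/r^2$. Hence both sides of \eqref{eq:Ephi} are continuous on $\cH$. Their kinetic parts agree. For $\varphi\in C_c^\infty(0,\infty)$, their potential parts have the same derivative along $\theta\mapsto\theta\varphi$. Indeed, $\partial_\theta u=\varphi/\sqrt w$, and the static part of \eqref{eq:sk} is $\sqrt w$ times that of $\Box\varphi-\cF$. Density gives \eqref{eq:Ephi}.
\end{proof}

We call $u$ a \emph{solution} on an interval $I$ if $\vec\varphi\in C(I;\cH)$, $r^{-3/2}\varphi\in L^2_{\rm loc}(I;L^2)$, and \eqref{eq:phi} holds in distributions for $r>0$. For smooth solutions the second condition is automatic, since $\varphi=O(r^2)$ at the origin.

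\subsection{Static solutions}
The existence of $Q_N$ will follow from Section~\ref{sec:nonrad}. Here we prove the other facts we need. They overlap with \cite{MT}, and we make no claim of priority for monotonicity or uniqueness.

Let $u$ be a nonconstant static solution of finite energy. By \eqref{eq:Wc}, Levinson's theorem applies to $\varphi''=(2r^{-2}-\cF/\varphi)\varphi$ at both ends. By \eqref{eq:pt}, $\varphi$ is asymptotic to a nonzero multiple of $r^2$ at $0$ and of $r^{-1}$ at $\infty$. Thus
\begin{equation}\label{eq:asy}
|u-N\pi|\sim r,\ \ |u_r|\lesssim1\quad(r\to0),\qquad |u|\sim r^{-2},\ \ |u_r|\lesssim r^{-3}\quad(r\to\infty).
\end{equation}
Define the radial pressure $P=\frac12wu_r^2-U$. Multiplying \eqref{eq:sk} by $u_r$ gives
\begin{equation}\label{eq:P}
P'=-ru_r^2+S^2/r^3 .
\end{equation}

\begin{lemma}\label{lem:mono}
We have $P\ge0$, and $u_r$ never vanishes.
\end{lemma}

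\begin{proof}
Let $h=2r^2P$. From \eqref{eq:P} and the definition of $P$,
\[
h'=4rS(u_r^2-1),\qquad r^2w(u_r^2-1)=h+S^2-r^4 .
\]
Suppose that $h(r_0)<0$ and $|\sin u(r_0)|\le r_0$. Then $|u_r(r_0)|<1$. As long as $|u_r|<1$ to the right of $r_0$, the function $h$ is nonincreasing and $|\sin u|\le r$, so $h+S^2-r^4\le h(r_0)<0$. Thus $|u_r|<1$ persists, and $h\le h(r_0)$ on $[r_0,\infty)$. This is impossible, since $h\to0$ at infinity by \eqref{eq:asy}.

So $S>r^2$ on each component $(r_1,r_2)$ of $\{h<0\}$. There
\[
h'\ge\frac{4S}{rw}h\ge\frac2rh,
\]
which means that $P$ is nondecreasing. But $P\to0$ as $r\downarrow r_1$, by \eqref{eq:asy} if $r_1=0$. This contradicts $P<0$, so $P\ge0$ everywhere.

If $u_r(r_0)=0$, then $P\ge0$ forces $\sin u(r_0)=0$. Uniqueness for the ODE would then make $u$ constant.
\end{proof}

\begin{prop}\label{prop:uniq}
There is at most one static solution $Q$ of finite energy and degree $N$, and $Q=0$ if $N=0$. Let $W_Q$ be \eqref{eq:W} evaluated at $Q$. Then $\psi''=(2r^{-2}-W_Q)\psi$ has no nonzero bounded solution on $(0,\infty)$.
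\end{prop}

\begin{proof}
For $N=0$, Lemma~\ref{lem:mono} gives $Q=0$, so $W_Q=0$ and the last claim is clear. By symmetry we may assume $N>0$.

A static solution is strictly decreasing, so we may use $y=u\in(0,N\pi)$ as the independent variable. With $S=\sin^2y$, define
\[
K(y,r,P)=\sqrt{2w(P+U)}=\Big(2(P+S)r^2+4S(P+S)+S^2+2S^3r^{-2}\Big)^{1/2}.
\]
On the solution $K=w|u_r|$, and \eqref{eq:P} gives
\begin{equation}\label{eq:ham}
\frac{dr}{dy}=-K_P,\qquad\frac{dP}{dy}=K_r .
\end{equation}
Let $P\ge0$ and $S>0$. As a function of $P$, $K$ is the square root of an increasing affine function, so $K_{PP}<0$. As a function of $r$, it is the length of a vector $(\alpha r,\beta,\gamma/r)$ with $\gamma>0$. Hence $K_{rr}\ge2\gamma^2r^{-4}/K>0$.

Take two solutions, and let $\delta r(y)$ and $\delta P(y)$ be the differences of their coordinates. By \eqref{eq:ham}, for $y\notin\pi\mathbb Z$,
\begin{equation}\label{eq:conv}
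\frac d{dy}(\delta r\,\delta P)=\int_0^1K_{rr}(\delta r)^2-K_{PP}(\delta P)^2\,d\theta\ge0 .
\end{equation}
Here the derivatives of $K$ are evaluated on the segment joining the two points, and the mixed derivatives have cancelled. By \eqref{eq:asy}, $r=O(y^{-1/2})$ and $P=O(y^2)$ as $y\to0$, while $r,P\to0$ as $y\to N\pi$. So $\delta r\,\delta P$ vanishes at both ends. Then \eqref{eq:conv} forces $\delta r\equiv0$.

Now let $\psi$ be a real bounded solution of the linear equation. By \eqref{eq:asy}, $W_Q\lesssim(1+r)^{-6}$. Levinson's theorem gives $|\psi|+r|\psi'|\lesssim\min(r^2,r^{-1})$ near both ends. On any compact interval, $\dot u=\psi/\sqrt w$ is the derivative at $Q$ of a family of solutions of the static ODE. The corresponding variations at fixed $y$ are
\[
\dot r=-\dot u/Q',\qquad \dot P=wQ'\dot u'+\big(\sin(2Q)\,Q'^2-U_u\big)\dot u+P'\dot r .
\]
Linearizing \eqref{eq:ham} gives
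\[
\frac d{dy}(\dot r\dot P)=K_{rr}\dot r^2-K_{PP}\dot P^2 .
\]
Since $P\ge0$, we have $|Q'|\ge|\sin Q|/\sqrt w$. With \eqref{eq:asy}, this gives $\dot r=O(r)$ at both ends, $\dot P=O(r^2)$ at $0$, and $\dot P=O(r^{-4})$ at $\infty$. So $\dot r\dot P$ vanishes at both ends. Hence $\dot r\equiv0$ and $\psi=0$.
\end{proof}

\section{Propagation estimates}

\subsection{The Morawetz estimate at the origin}
For an interval $I$ containing $t_0$, set
\[
\|\psi\|_{X(I)}=\|\vec\psi\|_{L^\infty(I;\cH)}+\|r^{-3/2}\psi\|_{L^2(I;L^2)} .
\]
A free wave with data in $C_c^\infty$ is $O(r^2)$ at the origin and satisfies the Morawetz identity
\[
\frac d{dt}\int_0^\infty\psi_t\psi_r\,dr=-2\int_0^\infty\frac{\psi^2}{r^3}\,dr .
\]
By density and Duhamel's formula,
\begin{equation}\label{eq:lin}
\|\psi\|_{X(I)}\le C\big(\|\vec\psi(t_0)\|_\cH+\|\Box\psi\|_{L^1(I;L^2)}\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:gwp}]
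If $\|\varphi_1\|_{X(I)},\|\varphi_2\|_{X(I)}\le M$, then \eqref{eq:Wb} and \eqref{eq:pt} give
\[
\|\cF(r,\varphi_1)-\cF(r,\varphi_2)\|_{L^1(I;L^2)}\le C(1+M)|I|^{1/2}\|\varphi_1-\varphi_2\|_{X(I)} .
\]
Also $\cF(r,0)\in L^2$. By \eqref{eq:lin} and the contraction principle, there is a unique local solution, on an interval whose length depends only on $N$ and the $\cH$ norm of the data.

Since $\cF\in L^1_{\rm loc}L^2$, both $\frac12\|\vec\varphi\|_\cH^2$ and $\int\mathcal V\,dr$ have time derivative $\int\cF\varphi_t\,dr$. So $E$ is conserved by \eqref{eq:Ephi}. Lemma~\ref{lem:space} then bounds $\|\vec\varphi\|_\cH$, and the solution is global.
\end{proof}

The proof also gives the uniform bound
\begin{equation}\label{eq:unif}
\sup_{t\in\R}\Big(\|\varphi\|_{X([t,t+1])}+\|\cF(r,\varphi)\|_{L^1([t,t+1];L^2)}\Big)\lesssim1 .
\end{equation}

\subsection{An incoming/outgoing decomposition}
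We use the translation representation of Lax and Phillips \cite{LP}, which is explicit here. Define
\[
\cA f(r)=f(r)-\int_r^\infty\frac{f(s)}s\,ds,\qquad \cA^*f(r)=f(r)-\frac1r\int_0^rf(s)\,ds .
\]
An integration by parts shows that both operators are isometries of $L^2(0,\infty)$, so $\cA$ is unitary. The values of $\cA f$ on $(\sigma,\infty)$ depend only on those of $f$. Therefore
\begin{equation}\label{eq:Aext}
\|\cA f\|_{L^2(\sigma,\infty)}\le\|f\|_{L^2(\sigma,\infty)} .
\end{equation}
For $\vec\psi\in\cH$, put
\[
\Xi=\psi_r+\psi/r,\qquad\Theta=\cA\psi_t,\qquad Z(x)=\Theta(|x|)+\sgn(x)\,\Xi(|x|)\quad(x\in\R).
\]
Then $\|Z\|_{L^2(\R)}^2=2\|\vec\psi\|_\cH^2$. The map $\vec\psi\mapsto Z$ is onto $L^2(\R)$, with inverse given by
\begin{equation}\label{eq:inv}
\psi(r)=\frac1r\int_0^rs\,\Xi(s)\,ds,\qquad\psi_t=\cA^*\Theta .
\end{equation}

For a free wave with data in $C_c^\infty$ we have $\Xi_t=\Theta_r$ and $\psi_{tt}=(\partial_r-1/r)\Xi$. Since $\cA(\partial_r-1/r)=\partial_r$, it follows that $\Theta_t=\Xi_r$. Also $\Xi(t,0)=0$, so $Z_t=Z_x$ on the whole line. By density and Duhamel's formula, if $\Box\psi=f\in L^1_{\rm loc}L^2$, then
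\begin{equation}\label{eq:duh}
Z(t,x)=z(t+x)+\int_0^t\cA f(s,|x+t-s|)\,ds,\qquad z=Z(0,\cdot).
\end{equation}
Thus $Z(t,r)$ is the incoming wave at radius $r$, and $Z(t,-r)$ is the outgoing wave.

\subsection{The exterior estimate and the free channel}

\begin{prop}\label{prop:ext}
Suppose that $\vec\psi$ is bounded in $\cH$ for $t\ge0$, that $\Box\psi=f\in L^1_{\rm loc}L^2$, and that $|f|\lesssim r^{-5/2}$ for $r\ge2$. Then there is $g\in L^2(\R)$, with $\|g\|_{L^2}\le\sup_t\|Z(t)\|_{L^2}$, such that for $t\ge0$ and almost every $r>0$,
\begin{align}
Z(t,r)&=z(t+r)+\int_0^t\cA f(s,r+t-s)\,ds,\label{eq:in}\\
Z(t,-r)&=g(t-r)-\int_t^\infty\cA f(s,r+s-t)\,ds .\label{eq:out}
\end{align}
If $\psi_L$ is the free wave represented by $g(t+x)$, then
\begin{equation}\label{eq:cone}
\|\vec\psi(t)-\vec\psi_L(t)\|_\cH\le\|z-g\|_{L^2(t,\infty)}+\int_0^\infty\|f(s)\|_{L^2(|t-s|,\infty)}\,ds .
\end{equation}
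\end{prop}

\begin{proof}
By \eqref{eq:duh},
\[
Z(t,y-t)=z(y)+\int_0^t\cA f(s,|y-s|)\,ds .
\]
Fix $Y\in\R$. For $s\ge Y+2$, the integrand has $L^2(-\infty,Y)$ norm $O((s-Y)^{-2})$, by \eqref{eq:Aext}. So $Z(t,\cdot-t)$ converges in $L^2(-\infty,Y)$ for every $Y$. Call the limit $g$. Fatou's lemma gives the bound on $\|g\|_{L^2}$.

Formula \eqref{eq:in} is \eqref{eq:duh}. Formula \eqref{eq:out} follows from the definition of $g$ at $y=t-r$. Taking $L^2$ norms in both and using \eqref{eq:Aext} gives \eqref{eq:cone}.
\end{proof}

By \eqref{eq:Wc} and \eqref{eq:unif}, the proposition applies to $\psi=\varphi$.

\begin{rmk}
For $r\ge2$, the integrals in \eqref{eq:in} and \eqref{eq:out} are $O(r^{-3/2})$. Since $z,g\in L^2$, the substitution $|x|=ct^\beta$, $1\le c\le2$, gives
\[
\int_1^\infty t^{-\beta}\int_{t^\beta\le|x|\le2t^\beta}|Z(t,x)|^2\,dx\,dt<\infty\qquad\text{for }\tfrac13<\beta<1 .
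\]
This is the counterpart of the exterior Morawetz estimate of \cite{SS}, with the same range of $\beta$. We use the sharper form \eqref{eq:in}--\eqref{eq:out}, in which the free flux is separated from the interaction.
\end{rmk}

\section{Nonradiative states}\label{sec:nonrad}

We now show that the solution is close to the Skyrmion whenever little free flux is present.

\begin{prop}\label{prop:rig}
Let $\varphi_n$ correspond to solutions of degree $N$ with bounded energies, and let $z_n,g_n$ be given by Proposition~\ref{prop:ext}. Suppose that $t_n\to\infty$ and that
\[
\int_{t_n-T}^{t_n+T}z_n^2+g_n^2\,dy\to0\qquad\text{for every }T .
\]
Then a static solution $Q_N\in\cE_N$ exists. If $\varphi_Q$ is its transform, then $\varphi_n(t_n,\cdot)\to\varphi_Q$ locally uniformly on $[0,\infty)$.
\end{prop}

\begin{proof}
The $\cH$ bound makes $\varphi_n$ uniformly $\frac12$-H\"older in $r$. It is also uniformly $\frac12$-H\"older in $t$, by the inequality $\|v\|_{L^\infty}^2\le2\|v\|_{L^2}\|v_r\|_{L^2}$. So every subsequence has a further subsequence along which $\varphi_n(t_n+t,r)$ converges locally uniformly on $\R\times[0,\infty)$, to some $\psi$. The limit satisfies $\psi(t,0)=0$ and $\sup_t\|\psi_r\|_{L^2}<\infty$. It solves $\Box\psi=f:=\cF(r,\psi)$ for $r>0$. By Lemma~\ref{lem:space} and Proposition~\ref{prop:uniq}, it suffices to show that $\psi$ does not depend on $t$.

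Subtract \eqref{eq:out} from \eqref{eq:in} at time $t_n+t$. The free terms tend to zero in $L^2_{\rm loc}$ by hypothesis. The integrals converge by \eqref{eq:Wc} and dominated convergence. We obtain
\begin{equation}\label{eq:nr}
\frac1r(r\psi)_r(t,r)=\frac12\int_\R\cA f(s,r+|t-s|)\,ds\qquad(t\in\R,\ r>2).
\end{equation}
If $|f|\le Br^{-k}$ for all times and all $r\ge R\ge2$, with $k>1$, then the right side is at most $C_kBr^{1-k}$ for $r\ge R$.

\emph{Step 1: the far field.} Taking $k=5/2$ gives $|(r\psi)_r|\lesssim r^{-1/2}$, so $|\psi|\lesssim r^{-1/2}$ for $r\ge2$. Then \eqref{eq:Wb} gives $|f|\lesssim r^{-11/2}$, and so $|(r\psi)_r|\lesssim r^{-7/2}$. Hence
\[
\psi(t,r)=\frac{a(t)}r+\tilde\psi(t,r),\qquad|\tilde\psi|\lesssim r^{-7/2},
\]
uniformly in $t$, with $a$ bounded and continuous.

\emph{Step 2: $a$ is constant.} Since $\Box(1/r)=0$, we have $a''/r=f-\Box\tilde\psi$. Test this against $\theta(t)\chi(r/R)$, where $\theta\in C_c^\infty(\R)$ and $\chi\in C_c^\infty(1,2)$ with $\int\chi(s)s^{-1}ds=1$. The left side is $\langle a'',\theta\rangle$, and the right side is $O(R^{-5/2})$. So $a''=0$. A bounded affine function is constant.

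\emph{Step 3: $\psi$ is static for large $r$.} Fix $\sigma\in\R$. Let $d(t,r)=\psi(t+\sigma,r)-\psi(t,r)$, and let $D(R)$ be the supremum of $r|d(t,r)|$ over $t\in\R$ and $r\ge R$. By Steps 1 and 2, $D(R)$ is finite and $rd\to0$ as $r\to\infty$. Since $|\psi|\lesssim1/r$, \eqref{eq:Wb} gives
\[
|f(t+\sigma,r)-f(t,r)|\lesssim D(R)\,r^{-7}\qquad(r\ge R).
\]
Applying \eqref{eq:nr} to the difference yields $|(rd)_r|\lesssim D(R)r^{-5}$. Integrating from infinity gives $D(R)\lesssim R^{-4}D(R)$. So $D(R)=0$ for some large $R$.

\emph{Step 4: passing through the core.} For $r>0$ we have $d_{rr}-d_{tt}=qd$, where $|q|\le2r^{-2}$ by \eqref{eq:Wb}. Also $d=0$ for $r\ge R$. D'Alembert's formula, with $r$ as the evolution variable, gives
\[
\sup_t|d(t,r)|\le\int_r^R(s-r)\frac2{s^2}\sup_t|d(t,s)|\,ds .
\]
The suprema are locally bounded by \eqref{eq:pt}. Gronwall's inequality gives $d=0$ for all $r>0$. Since $\sigma$ was arbitrary, $\psi$ is static.
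\end{proof}

\section{Behavior of the remainder: proof of Theorem~\ref{thm:main}}

Let $u$ be a solution of degree $N$. Since $z,g\in L^2$, Proposition~\ref{prop:rig} applies with $\varphi_n=\varphi$ along every sequence $t_n\to\infty$. Thus $Q=Q_N$ exists, it is unique by Proposition~\ref{prop:uniq}, and
\[
\eta(t):=\varphi(t)-\varphi_Q\to0\quad\text{locally uniformly as }t\to\infty .
\]
We have $\Box\eta=f:=\cF(r,\varphi)-\cF(r,\varphi_Q)$, and $|f|\lesssim r^{-5/2}$ for $r\ge2$.

\subsection{Decay of the interaction}
We claim that for each fixed $T$,
\begin{equation}\label{eq:fdec}
\int_{t-T}^{t+T}\|f(s)\|_{L^2}\,ds\to0\qquad(t\to\infty).
\end{equation}
For any $\epsilon\in(0,1)$, the region $r\ge\epsilon$ is handled by dominated convergence.

Near the origin, $|\cF(r,\varphi)|\le3\varphi^2/r^2$ by \eqref{eq:Wb}. Put $Y(s)=\|r^{-3/2}\varphi(s)\|_{L^2}$. By Cauchy--Schwarz,
\[
\varphi^2=2\int_0^r\varphi\varphi_r\lesssim r^{3/2}Y,\qquad\text{so}\qquad
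\int_0^\epsilon\frac{\varphi^4}{r^4}\,dr\lesssim Y\int_0^\epsilon\frac{\varphi^2}{r^{5/2}}\,dr\le\epsilon^{1/2}Y^3 .
\]
Since $\varphi_Q=O(r^2)$, it follows that $\|f(s)\|_{L^2(0,\epsilon)}\lesssim\epsilon^{1/4}(1+Y(s)^{3/2})$. By \eqref{eq:unif}, this contributes $O_T(\epsilon^{1/4})$ to \eqref{eq:fdec}, uniformly in $t$. The claim follows.

Now apply Proposition~\ref{prop:ext} to $\eta$, and call the resulting free wave $\eta_L$. In \eqref{eq:cone}, the times with $|t-s|\ge T\ge2$ contribute $O(1/T)$. The other times contribute $o(1)$, by \eqref{eq:fdec}. Hence
\begin{equation}\label{eq:etares}
\|\vec\eta(t)-\vec\eta_L(t)\|_\cH\to0 .
\end{equation}

\subsection{Return to the original unknown}
Set $u_L=\eta_L/r$, which solves \eqref{eq:free}, and fix $R\ge2$.

By \eqref{eq:inv}, the values of $\vec\eta_L(t)$ on $(0,R)$ are determined by those of its representative on $(-R,R)$. These tend to zero in $L^2$. So $\partial_r\eta_L$, $\partial_t\eta_L$ and $\eta_L/r$ tend to zero in $L^2(0,R)$. By \eqref{eq:etares}, $(\varphi_r,\varphi_t)\to(\varphi_Q',0)$ in $L^2(0,R)^2$. Lemma~\ref{lem:space} now shows that $e(u(t))\to e(Q)$ in $L^1(0,R)$, and that the part of the norm in \eqref{eq:res} coming from $(0,R)$ tends to zero.

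For $r\ge R$ we have $u^2\lesssim1/r$. Therefore
\[
|\sqrt w-r|\lesssim r^{-2},\qquad|\varphi-ru|\lesssim r^{-2}|u|,\qquad|\Lambda_r(r,u)-u|\lesssim r^{-3}|u| .
\]
It follows that $\varphi_t-ru_t$, $\varphi_r-(ru)_r$ and $\varphi/r-u$ are $O(R^{-3})$ in $L^2(R,\infty)$, uniformly in $t$. The same holds for $Q$. By \eqref{eq:etares}, the upper limit of the norm in \eqref{eq:res} is $O(R^{-3})$. Letting $R\to\infty$ proves \eqref{eq:res}.

Finally, for $r\ge R$,
\[
e(u)=\tfrac12\big(r^2(u_t^2+u_r^2)+2u^2\big)\big(1+O(R^{-1})\big).
\]
Split $E(u)$ at $r=R$, let $t\to\infty$, and then let $R\to\infty$. This gives \eqref{eq:en}. \qed

\section{The global Morawetz estimate: proof of Theorem~\ref{thm:mor}}

By time reversal it suffices to consider $t\ge0$. For $\mu>0$, define
\[
\|\psi\|_M=\esssup_{x\in\R}\|e^{-\mu t}Z(t,x)\|_{L^2_t(0,\infty)},\qquad
\|f\|_{M^*}=\int_0^\infty\|e^{-\mu t}f(t,r)\|_{L^2_t(0,\infty)}\,dr .
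\]
By Fubini's theorem, $\|\cA f\|_{M^*}\le2\|f\|_{M^*}$. Minkowski's inequality in \eqref{eq:duh} and \eqref{eq:inv} gives, uniformly in $\mu$,
\begin{gather}
\|\psi\|_M\le\sqrt2\,\|\vec\psi(0)\|_\cH+4\|\Box\psi\|_{M^*},\label{eq:M1}\\
\|e^{-\mu t}\psi(\cdot,r)/r\|_{L^2_t}+\|e^{-\mu t}\psi_t(\cdot,r)\|_{L^2_t}\le3\|\psi\|_M\quad\text{for a.e. }r.\label{eq:M2}
\end{gather}
Also $\|\eta\|_M<\infty$ for each $\mu>0$, by \eqref{eq:duh} and \eqref{eq:unif}.

\subsection{The linearized flow}
The next lemma is an instance of the limiting absorption argument \cite{Ag}.

\begin{lemma}\label{lem:lap}
There are $\mu_0,C_*>0$, depending only on $N$, with the following property. If $0<\mu\le\mu_0$, $\|\eta\|_M<\infty$ and $\Box\eta=W_Q\eta+f_1$, then
\[
\|\eta\|_M\le C_*\big(\|\vec\eta(0)\|_\cH+\|f_1\|_{M^*}\big).
\]
\end{lemma}

\begin{proof}
For $\operatorname{Im}\tau>0$, the resolvent $R_0(\tau)=(-\partial_r^2+2r^{-2}-\tau^2)^{-1}$ has kernel
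\[
\tau^{-1}j(\tau r_<)\,k(\tau r_>),\qquad j(\xi)=\frac{\sin\xi}\xi-\cos\xi,\qquad k(\xi)=e^{i\xi}\Big(\frac1\xi-i\Big),
\]
where $r_<$ and $r_>$ are the smaller and the larger of the two radii. The kernel extends continuously to $\operatorname{Im}\tau\ge0$, and it is bounded there by $C\min(r_<,|\tau|^{-1})$. Recall that $0\le W_Q\lesssim(1+r)^{-6}$. So
\[
T(\tau)=W_Q^{1/2}R_0(\tau)W_Q^{1/2}
\]
is a continuous family of Hilbert--Schmidt operators on the closed upper half-plane, and it tends to zero as $|\tau|\to\infty$.

Suppose that $\tau$ is real and $T(\tau)\phi=\phi$. Then $\psi=R_0(\tau)W_Q^{1/2}\phi$ solves $\psi''=(2r^{-2}-W_Q-\tau^2)\psi$, and $|\psi|\lesssim\min(r,1)$. If $\tau=0$, Proposition~\ref{prop:uniq} gives $\psi=0$. If $\tau\ne0$, the kernel shows that $\psi=ce^{i\tau r}+o(1)$ at infinity. Since $\psi$ vanishes at the origin, it is a complex multiple of a real solution. By Levinson's theorem, a nonzero real solution has nonzero components along both $e^{i\tau r}$ and $e^{-i\tau r}$. So again $\psi=0$, and $\phi=W_Q^{1/2}\psi=0$.

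By the Fredholm alternative and continuity, $(I-T(\tau))^{-1}$ is uniformly bounded on a strip $0\le\operatorname{Im}\tau\le\mu_0$.

Let $\eta_0$ solve $\Box\eta_0=f_1$ with the same data as $\eta$. Write $\hat\eta(\tau)=\int_0^\infty e^{i\tau t}\eta\,dt$ for $\operatorname{Im}\tau=\mu$. Then $\hat\eta=\hat\eta_0+R_0(\tau)W_Q\hat\eta$, and so
\[
(I-T(\tau))W_Q^{1/2}\hat\eta=W_Q^{1/2}\hat\eta_0 .
\]
Cauchy--Schwarz, Plancherel's theorem and \eqref{eq:M2} give
\[
\|W_Q\eta\|_{M^*}\lesssim\|e^{-\mu t}W_Q^{1/2}\eta\|_{L^2_{t,r}}\lesssim\|e^{-\mu t}W_Q^{1/2}\eta_0\|_{L^2_{t,r}}\lesssim\|\eta_0\|_M ,
\]
with constants depending only on $N$. Applying \eqref{eq:M1} to $\eta_0$ and then to $\eta$ finishes the proof.
\end{proof}

\subsection{Counting the exceptional times}
For $\eta=\varphi-\varphi_Q$, Lemma~\ref{lem:lap} applies with
\[
f_1=(\overline W-W_Q)\eta,\qquad\overline W=\int_0^1W(r,\varphi_Q+\theta\eta)\,d\theta .
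\]
By \eqref{eq:Wc}, $|\overline W-W_Q|\lesssim\min(r^{-3/2},r^{-3})$, and $r$ times this bound is integrable. By \eqref{eq:M2}, we can choose $R=R(N,E_0)$ so that the region $r\notin[1/R,R]$ contributes at most $\|\eta\|_M/(4C_*)$ to $\|f_1\|_{M^*}$.

On $[1/R,R]$ we have $|\overline W-W_Q|\lesssim_R|\eta|$. So there is $\epsilon=\epsilon(N,E_0)>0$ such that the times outside
\[
B=\Big\{t\ge0:\sup_{r\le R}|\eta(t,r)|>\epsilon\Big\}
\]
contribute at most another $\|\eta\|_M/(4C_*)$. By \eqref{eq:pt}, the times in $B$ contribute $O_R(|B|^{1/2})$. Absorbing the first two terms, we obtain
\begin{equation}\label{eq:B}
\|\eta\|_M\le C(N,E_0)\big(1+|B|^{1/2}\big).
\end{equation}

It remains to bound $|B|$. Let $z$ and $g$ be the functions attached to $\varphi$ by Proposition~\ref{prop:ext}. There are $T,\delta>0$, depending only on $N$ and $E_0$, such that every $t\in B$ with $t\ge T$ satisfies
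\[
\int_{t-T}^{t+T}z^2+g^2\,dy\ge\delta .
\]
Otherwise, taking $T=n$ and $\delta=1/n$ would produce a sequence contradicting Proposition~\ref{prop:rig}. Integrating over $t\in B$ gives
\[
|B|\le T+\frac{2T}\delta\big(\|z\|_{L^2}^2+\|g\|_{L^2}^2\big)\le C(N,E_0).
\]
Insert this into \eqref{eq:B}, use \eqref{eq:M2}, and let $\mu\to0$. Since $|u-Q_N|\le|\eta|/r$ and $wu_t^2=\eta_t^2$, Theorem~\ref{thm:mor} follows. \qed

\end{document}
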